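\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\theoremstyle{remark}
\newtheorem{Qu}[Thm]{Question}

\newcommand{\Z}{{\mathbb Z}}

\begin{document}

\title[A coarse Kuratowski theorem]{A coarse Kuratowski theorem for simply connected spaces and graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a simply connected proper geodesic space is quasi-isometric to a planar graph if and only if, for some $K$, it has no $K$-fat $K_{3,3}$ minor. The same holds for every connected locally finite graph whose cycle space is generated by cycles of bounded length, with linear control of the constants. This proves the coarse Kuratowski conjecture of Georgakopoulos and Papasoglu for these spaces.
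\end{abstract}
\maketitle

\section{Introduction}
\subsection{Statements}

Fujiwara and Papasoglu \cite{FP} proved that geodesic planes and planar graphs have asymptotic dimension at most three. The bound was lowered to two in \cite{JL}, \cite{BBE}. Planarity enters their proof through one fact: a metric annulus contains no theta curve whose three arcs are far apart. This suggests that planarity at large scales should be recognized by excluding configurations of this kind, which are now called fat minors.

Let $H$ be a finite graph and $X$ a graph or a geodesic space. A {\it $K$-fat $H$ minor} in $X$ consists of a connected set $B_v$ for each vertex $v$ of $H$ and a path $P_e$ from $B_u$ to $B_v$ for each edge $e=uv$. Any two of these sets must be at distance at least $K$, unless they are $B_v$ and $P_e$ with $v\in e$. If $X$ is quasi-isometric to a planar graph then, for large $K$, it has no $K$-fat $K_5$ or $K_{3,3}$ minor. The {\it coarse Kuratowski conjecture} of Georgakopoulos and Papasoglu \cite{GP} asserts the converse.

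We prove the conjecture for spaces that are simply connected at large scales. Cycle spaces are taken with coefficients in $\Z/2$.

\begin{Thm}\label{Main}
There is a constant $C$ with the following property. Let $K\ge1$ be an integer and let $G$ be a connected, locally finite graph whose cycle space is generated by cycles of length at most $K$. If $G$ has no $K$-fat $K_{3,3}$ minor, then there is a planar graph $\Pi$ with $V(\Pi)=V(G)$ such that for all vertices $x,y$,
$$\frac1C\left\lceil \frac{d_G(x,y)}{K}\right\rceil\le d_\Pi(x,y)\le C\left\lceil \frac{d_G(x,y)}{K}\right\rceil .$$
\end{Thm}

The theorem applies to finite graphs, and the constant does not depend on the degrees. There is no need to exclude $K_5$.

\begin{Cor}\label{spaces}
Let $X$ be a proper geodesic space with $H_1(X;\Z/2)=0$, for example a simply connected complete Riemannian manifold of any dimension. Then $X$ is quasi-isometric to a planar graph if and only if, for some $K$, it has no $K$-fat $K_{3,3}$ minor.
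\end{Cor}

In a hyperbolic graph, and in a Cayley graph of a finitely presented group, the cycle space is generated by cycles of bounded length. So Theorem \ref{Main} gives the same characterization for all locally finite hyperbolic graphs and for finitely presented groups. The proofs are completed in Section \ref{section.proof}.

The coarse Kuratowski conjecture is a case of the fat minor conjecture of \cite{GP}, which predicted that a space with no $K$-fat $H$ minor is quasi-isometric to a graph with no $H$ minor. This is true for $K_3$ \cite{GP}, for $K_4$ \cite{AJKW} and for $K_{2,t}$ \cite{ADG1}, where the resulting graphs have bounded tree-width. It is false in general \cite{DHIM}, and already for $K_6$ and $K_{2,2,2}$ \cite{ADG2}. Graphs with no $K$-fat $H$ minor are known to have bounded Assouad--Nagata dimension \cite{HIMW}.

Albrechtsen \cite{A} proved a coarse Menger theorem for graphs whose cycle space is generated by short cycles, and asked whether the coarse Kuratowski conjecture holds for them (see the discussion of Conjecture 5.3 there). Theorem \ref{Main} answers this for locally finite graphs. The closest earlier result is due to MacManus \cite{M}: a finitely presented group that excludes some finite graph as a fat minor is virtually planar. His proof depends on the group action. A topological antecedent of Corollary \ref{spaces} is Claytor's characterization of the Peano continua that embed in the sphere \cite{C}.

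We do not prove the coarse Kuratowski conjecture in general. In Section \ref{section.questions} we say what is missing.

We use one substantial result without proof. A {\it string graph} is the intersection graph of a family of curves in the plane.

\begin{Thm}[Davies \cite{D}]\label{string}
There is a constant $c$ such that for every finite connected string graph $S$ there is a planar graph $\Pi$ with $V(\Pi)=V(S)$ and $d_S/c\le d_\Pi\le c\,d_S$.
\end{Thm}

Planar emulators of string graphs were also constructed by Chang, Conroy, Tan and Zheng \cite{CCTZ}. Because of Theorem \ref{string}, it is enough to draw $G$ in the plane so that parts that are far apart in $G$ do not meet.

\subsection{Idea of proofs}

As in \cite{FP}, we study the distance $h$ from a base point. Fix a large constant $L$ and a component $D$ of $\{h\ge t+L\}$. The points at height $t$ from which one can climb quickly to $D$ are called the tips of $D$. They lie in a connected part of the sphere $\{h=t\}$, and this is our only use of the cycle space (Section 2).

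Each tip is joined both to $D$ and to the base point. So a connected set near the sphere cannot reach three distant tips without creating a fat $K_{3,3}$. In Section 3 we deduce that the tips have a cyclic order. Nearby tips are nearby in this order, distant paths above the sphere do not interlace, and the orders at consecutive heights agree.

In Section 4 we draw the graph one height at a time, in the manner of the planarity test of \cite{LEC}. The part not yet drawn lives in discs, whose boundaries carry the tips. When $D$ breaks into several components we have to cut its disc. The components need not occupy disjoint arcs of tips, since the geodesics going down from them may cross. We find a cut for which every misplaced geodesic can be led to the correct side by a few short connections, which we call wires.

The number of steps is unbounded, so errors must not accumulate. They do not, since each order is read from $G$ rather than from the previous step, and since cutting along a wire produces wires of no greater size. We make no attempt to keep the constants small.

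\section{Hubs and spheres}

In Sections 2--4, $G$ is a connected, locally finite graph with no $3$-fat $K_{3,3}$ minor, whose cycle space is generated by triangles. Theorem \ref{Main} is reduced to this case in Section \ref{section.proof}. We write $d=d_G$, and $B(x,R)$ for the closed ball. Paths may repeat vertices.

Every fat minor we use will come from the next lemma. We call the sets $H_j$ in it {\it hubs}.

\begin{Lem}\label{hubs}
There do not exist connected sets $H_1,H_2,H_3$, vertices $x_1,x_2,x_3$ and paths $Q_{ij}$ from $x_i$ to $H_j$ such that
\begin{enumerate}
\item $d(H_j,H_l)\ge15$ and $d(Q_{ij},H_l)>3$ whenever $j\ne l$;
\item $d(Q_{ij},Q_{i'l})\ge9$ whenever $i\ne i'$.
\end{enumerate}
\end{Lem}

\begin{proof}
Stop $Q_{ij}$ at its first vertex at distance $3$ from $H_j$, and let $X_i$ be the union of the three stopped paths from $x_i$. Then $d(X_i,H_j)=3$ for all $i,j$. Join $X_i$ to $H_j$ by a path of length $3$. The sets $X_i$ are at least $9$ apart and the hubs are at least $15$ apart, so this is a $3$-fat $K_{3,3}$ minor.
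\end{proof}

Fix a vertex $o$, and call $h(x)=d(o,x)$ the {\it height} of $x$. For $x\ne o$ choose a neighbour $p(x)$ of height $h(x)-1$. The vertices $x,p(x),p^2(x),\dots,o$ are the {\it ancestors} of $x$, and they form its {\it root path}. Let $G_t$ be the subgraph induced by $\{h\ge t\}$.

The following lemma is a case of a standard argument, see \cite{T}.

\begin{Lem}\label{sphere}
Let $t\ge1$. In each component of $G_t$, the vertices of height $t$ induce a connected subgraph.
\end{Lem}

\begin{proof}
Suppose they split into non-empty sets $X,Y$ with no edge between them. Let $E$ be the set of edges from $X$ to height $t-1$. Join a vertex of $X$ to a vertex of $Y$ inside $G_t$, and close this path with two root paths. The resulting closed walk uses exactly one edge of $E$.

On the other hand, let $xwz$ be a triangle with $x\in X$ and $h(w)=t-1$. Either $h(z)=t-1$, or $h(z)=t$ and so $z\in X$. In both cases the triangle has exactly two edges in $E$. Thus every sum of triangles has an even number of edges in $E$, a contradiction.
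\end{proof}

We fix the constants
$$\rho=30,\quad s=100\rho,\quad r=10s,\quad \sigma=10^4r,\quad \tau=10^3\sigma,\quad L=10^4\tau .$$

\section{The cyclic order on tips}

\subsection{Tips}
Fix $t\ge L$ and a component $D$ of $G_{t+L}$.

\begin{Def}[Rays and tips]
A {\it ray} is a path $y_0,y_1,\dots,y_n$ with $h(y_0)=t$ and $y_n\in D$, such that $h(y_i)\ge t+i/2$ for all $i$. A {\it tip} of $(t,D)$ is the first vertex of a ray.
\end{Def}

There are finitely many tips. They include the ancestors at height $t$ of the vertices of $D$. For each tip $y$ fix a ray, and let $\Lambda(y)$ be the union of this ray and the root path of $y$.

Let $\gamma$ be a path starting at $y$ whose $i$-th vertex satisfies $|h-t|\ge i/2$. Rays, root paths and ascending paths have this property. If $|h(w)-t|\le e$ and $d(w,y)\ge R$, then the $i$-th vertex of $\gamma$ is at distance at least $\max\{i/2-e,\,R-i\}$ from $w$. Hence
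\begin{equation}\label{steep}
d(w,\gamma)\ge (R-2e)/3 .
\end{equation}

\begin{Lem}[The three tips lemma]\label{three}
Let $x_1,x_2,x_3$ be tips and let $r_1,r_2,r_3\in[\rho,L/10]$ be integers, with $d(x_i,x_j)\ge20\max\{r_i,r_j\}$ for $i\ne j$. There is no connected set $U$ such that $|h-t|\le\min_i r_i$ on $U$ and
$$d(U,\Lambda(x_i))>3,\qquad d(U,x_i)\le r_i\qquad(i=1,2,3).$$
\end{Lem}

\begin{proof}
Suppose $U$ exists, and put $H_1=U$. Let $H_2$ be the union of $D$ and the rays of the $x_i$, with the first $4r_i$ steps of the $i$-th ray removed. Let $H_3$ be the union of the root paths of the $x_i$, with the first $2r_i$ steps of the $i$-th path removed. These sets are connected, and their heights show that they are at least $\rho$ apart.

Let $Q_{i1}$ be a shortest path from $x_i$ to $U$, and let $Q_{i2},Q_{i3}$ be the removed initial parts. All three lie in $B(x_i,4r_i)$, so condition (2) of Lemma \ref{hubs} holds.

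The paths $Q_{i2}$ and $Q_{i3}$ are more than $3$ from $U$ by assumption. Comparing heights, $d(Q_{i2},H_3)>3$ and $d(Q_{i3},H_2)>3$. On $Q_{i1}$ we have $|h-t|\le r_i$. So $Q_{i1}$ is at least $r_i$ from $D$ and from the parts of $\Lambda(x_i)$ that were put in $H_2\cup H_3$. By \eqref{steep} it is at least $5r_i$ from $\Lambda(x_j)$ for $j\ne i$. This contradicts Lemma \ref{hubs}.
\end{proof}

\subsection{Construction of the order}
Let $\Sigma$ be the set of vertices of height $t$ in the component of $G_t$ containing $D$. It contains all the tips, and it is connected by Lemma \ref{sphere}. Fix a maximal set $N$ of tips at mutual distance at least $s$. We call its elements {\it net points}.

Define a graph $\Gamma$ on $N$ as follows. Distinct net points $x,y$ are adjacent if some path in $\Sigma$ joins $B(x,\rho)$ to $B(y,\rho)$ and stays at distance at least $\rho$ from $N$. Fix one such {\it connecting path} for each edge.

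\begin{Lem}\label{cycle}
The graph $\Gamma$ is a path or a cycle.
\end{Lem}

\begin{proof}
It is connected because $\Sigma$ is. Suppose $x$ has three neighbours $x_1,x_2,x_3$. Let $U$ be the union of $B(x,\rho)$ and the three connecting paths. By \eqref{steep}, $d(U,\Lambda(x_i))\ge\rho/3$. This contradicts Lemma \ref{three} with $r_1=r_2=r_3=\rho$.
\end{proof}

We order $N$ cyclically along $\Gamma$, closing up if $\Gamma$ is a path. Assign to each tip $y$ a nearest net point $\bar y$, so that $d(y,\bar y)<s$. Replace each net point by the block of tips assigned to it, listed in any order. This gives the {\it cyclic order on the tips of $(t,D)$}, which we consider up to reversal.

Two tips $a,a'$ determine two closed arcs of this order. If $a=a'$, these are $\{a\}$ and the whole circle. The pair $b,b'$ {\it interlaces} $a,a'$ if $b$ lies on one of the closed arcs and $b'$ on the other. In particular two pairs with a common tip interlace.

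Consider a subpath of $\Gamma$ with distinct ends $b,b'$. Its {\it track} is the union of the connecting paths of its edges and the balls $B(x,\rho)$ around its interior vertices. The track is connected, meets $B(b,\rho)$ and $B(b',\rho)$, and satisfies $|h-t|\le\rho$. By \eqref{steep}, it is at least $\rho/3$ from $\Lambda(a)$ for every net point $a$ that is not an interior vertex of the subpath.

\begin{Lem}\label{track}
Let $\mu\in[\rho,L/10]$ be an integer and let $Z$ be the track of a subpath of $\Gamma$ from $b$ to $b'$. Let $a$ be a net point not on this subpath, with $d(a,b),d(a,b')\ge20\mu$. Then $d(a,Z)>\mu$.
\end{Lem}

\begin{proof}
Apply Lemma \ref{three} to $U=Z$, the tips $a,b,b'$ and the numbers $\mu,\rho,\rho$.
\end{proof}

\subsection{Three properties of the order}

\begin{Lem}\label{near}
Let $\mu\in[s,L/100]$ be an integer and let $y,y'$ be tips with $d(y,y')\le\mu$. Then one of the two arcs between $y$ and $y'$ contains only tips within $100\mu$ of $y$.
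\end{Lem}

\begin{proof}
Suppose that each arc contains a tip more than $100\mu$ from $y$, and let $b,b'$ be the net points of these two tips. Put $a=\bar y$ and $a'=\bar y'$. Then $d(a,a')\le3\mu$, while $b$ and $b'$ are more than $60\mu$ from $a$ and $a'$. Blocks are intervals of the order, so these four net points are distinct and the two pairs interlace.

One of the two arcs of $N$ between $b$ and $b'$ is a subpath of $\Gamma$. It contains exactly one of $a,a'$. So its track passes within $3\mu$ of the other one, contrary to Lemma \ref{track}.
\end{proof}

\begin{Def}[Arch]
Let $D^*$ be the component of $G_{t+3r}$ containing $D$. An {\it arch} is a path that starts at a tip, ascends in $3r$ steps to $D^*$, moves inside $D^*$, and descends in $3r$ steps to a tip.
\end{Def}

\begin{Lem}\label{arch}
If the ends of two arches $P,Q$ interlace, then $d(P,Q)\le\sigma$.
\end{Lem}

\begin{proof}
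Let $a,a'$ be the ends of $P$ and $b,b'$ those of $Q$, and suppose $d(P,Q)>\sigma$. If $d(a,a')\le50r$, then by Lemma \ref{near} one of $b,b'$ is within $5000r<\sigma$ of $a$. So $d(a,a')>50r$, and likewise $d(b,b')>50r$. Hence the four net points are more than $40r$ apart, and $\bar a,\bar a'$ interlace $\bar b,\bar b'$.

One of the arcs of $N$ between $\bar a$ and $\bar a'$ is a subpath of $\Gamma$. We may assume that it contains $\bar b$ and not $\bar b'$. Let $Z$ and $Z'$ be the tracks of its parts from $\bar b$ to $\bar a$ and from $\bar b$ to $\bar a'$. By Lemma \ref{track}, $Z$ is more than $2r$ from $\bar a'$ and $\bar b'$, and $Z'$ is more than $2r$ from $\bar a$ and $\bar b'$.

We define three hubs. Let $H_1$ be the part of $P$ of height at least $t+2r$, and let $H_3=\{h\le t-2r\}$. To form $H_2$, start with $B(\bar b,\rho)$. Add a path from it in $Z$, stopped when it first reaches distance $r$ from $a$. Add a path from it in $Z'$, stopped when it first reaches distance $r$ from $a'$. Then $|h-t|\le\rho$ on $H_2$, and
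$$d(H_2,a)=d(H_2,a')=r,\qquad d(H_2,b')\ge r .$$
The hubs are far apart by their heights.

Put $x_1=a$. Join it to $H_1$ along $P$, to $H_2$ by a shortest path, and to $H_3$ along its root path. These three paths lie in $B(a,2r)$. Each is more than $3$ from the other two hubs, by heights and \eqref{steep}. Do the same for $x_2=a'$.

Let $x_3$ be a vertex of $Q$ in $D^*$. Join it to $H_1$ inside $D^*$. This path has height at least $t+3r$, so it is at least $r$ from $H_2$, from $H_3$ and from the six earlier paths. Join $x_3$ to $H_2$ by following $Q$ to $b$ and then a geodesic to $\bar b$. Join $x_3$ to $H_3$ by following $Q$ to $b'$ and then the root path of $b'$. These two paths stay within $2r$ of $Q$, so they are at least $\sigma-4r$ from $H_1$ and from the six earlier paths. The first has height at least $t-s$, so it is far from $H_3$. The second is more than $3$ from $H_2$ by heights and \eqref{steep}. This contradicts Lemma \ref{hubs}.
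\end{proof}

Let $D'\subset D$ be a component of $G_{t+L+1}$. If $y$ is a tip of $(t+1,D')$, then $p(y)$ is a tip of $(t,D)$.

\begin{Lem}\label{compatible}
Let $X$ be a set of net points of $(t+1,D')$ at mutual distance at least $1000s$. Then $p$ carries the cyclic order on $X$ to the cyclic order on $p(X)$, up to reversal.
\end{Lem}

\begin{proof}
A cyclic order is determined up to reversal by which pairs interlace. So we may assume $X=\{x_1,x_2,x_3,x_4\}$. Let $y_i$ be the net point of $(t,D)$ assigned to $p(x_i)$. Then $d(x_i,y_i)\le s$, and the $y_i$ are ordered as the $p(x_i)$ are.

Some subpath of $\Gamma$ visits the four points $y_i$ in their cyclic order. This defines a Hamiltonian path on $\{1,2,3,4\}$, and each of its edges $ij$ corresponds to a track. The points $x_i$ define a second Hamiltonian path in the same way. By Lemma \ref{track} with $\mu=30s$, applied at height $t$ or $t+1$, the track of an edge $ij$ of either path is more than $29s$ from $y_l$ for $l\ne i,j$.

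If the union of the two Hamiltonian paths has maximum degree two, the orders agree. Otherwise we may assume that $4$ is adjacent to $1,2,3$ in the union. Let $U$ consist of $B(y_4,2s)$ and, for $i=1,2,3$, a path from this ball in the track of $4i$, stopped when it first reaches distance $20s$ from $y_i$. Then $|h-t|\le2s$ on $U$ and $d(U,y_i)=20s$. By \eqref{steep}, $d(U,\Lambda(y_i))>3$. This contradicts Lemma \ref{three} with $r_i=20s$.
\end{proof}

\section{Drawing the graph}

Fix $n\ge1$ and let $F$ be the subgraph induced by $B(o,n)$. The aim of this section is the following.

\begin{Prop}\label{drawing}
There is a string graph $S$ on $V(F)$ that contains $F$, and in which adjacent vertices are at distance at most $250L$ in $G$.
\end{Prop}

\subsection{Wires and pictures}
Let $t$ and $D$ be as in Section 3. If $h(x)\ge t$, the {\it foot} $f(x)$ is the ancestor of $x$ at height $t$. The {\it stem} of $x$ is the part of its root path from $x$ to $f(x)$. We also speak of the foot of a stem.

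\begin{Def}[Wire]
A {\it wire} of $(t,D)$ is a pair $w=\{z,z'\}$ of vertices with heights in $[t,t+2L]$ and $d(z,z')\le\tau$, such that $f(z),f(z')$ are tips and one of $z,z'$ is an ancestor of a vertex of $D$. Its {\it ends} are $f(z)$ and $f(z')$. Its {\it trace} consists of the two stems and a geodesic from $z$ to $z'$.
The wire is {\it low} if $\min\{h(z),h(z')\}\le t+3\tau$.
\end{Def}

A trace has diameter at most $5L$. The ends of a low wire are within $9\tau$ of each other. The trace of any other wire is an arch. So Lemmas \ref{near} and \ref{arch} give:
\begin{equation}\label{cross}
\text{if the ends of two wires interlace, all four are within $20L$ of each other.}
\end{equation}

A {\it state} is a quadruple $(t,D,V,W)$, where $W$ is a set of wires of $(t,D)$ and $V$ is a union of components of $F\cap D\cap G_{t+2L}$. We call these components the {\it pieces} of the state. The {\it entries} of a piece are its vertices of height $t+2L$, and the {\it stems of a piece} are the stems of its entries. Every piece has an entry, and the foot of an entry is a tip. Two stems of a piece, joined by a path inside the piece, form an arch.

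A {\it stroke} is a curve labelled by a vertex of $G$. Given a finite family of strokes and a set $A$ of vertices, two objects are {\it $(A,R)$-joined} if they lie in a connected union of strokes whose labels are all within $R$ of $A$.

\begin{Def}[Picture]
A {\it picture} of the state $(t,D,V,W)$ consists of a closed disc, a finite family of strokes in it, and a point $q_x$ of the disc for each $x\in V$, satisfying the following conditions.
\begin{enumerate}[(P1)]
\item For each tip $y$ one of the strokes is a non-degenerate arc of the boundary, labelled $y$ and called the {\it mark} of $y$. The marks are disjoint and occur in the cyclic order of the tips. Other strokes meet the boundary only in marks.
\item If two strokes meet, their labels are within $100L$. If one of them is a mark, their labels are within $50L$.
\item For $w\in W$, the marks of the two ends of $w$ are $(w,2L)$-joined.
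\item For each entry $x$, the point $q_x$ and the mark of $f(x)$ are $(x,50L)$-joined.
\item For adjacent $x,y\in V$, the points $q_x,q_y$ are $(\{x,y\},60L)$-joined.
\end{enumerate}
\end{Def}

A picture of a state is also a picture of any state obtained by deleting wires. We will show that every state has a picture.

\begin{Lem}\label{empty}
Every state with $V=\emptyset$ has a picture.
\end{Lem}

\begin{proof}
Take a round disc with marks. For each wire with distinct ends, draw the straight chord between the midpoints of their marks, and label it by one of the ends. Two chords meet only if their ends interlace, so (P2) follows from \eqref{cross}.
\end{proof}

\subsection{Cutting a disc}

\begin{Lem}\label{cut}
Let $(t,D,V,W)$ be a state, and let $I_1,I_2$ be the closed arcs determined by two tips $u,v$. Let $V=V_1\sqcup V_2$, where each $V_i$ is a union of pieces. Suppose that for each entry $x\in V_i$, either $f(x)\in I_i$ or a chain of at most three wires of $W$ leads from $f(x)$ to a tip in $I_i$, consecutive wires having an end in common. Let $W_i$ be the set of wires of $W$ with an end outside $I_{3-i}$.

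If both states $(t,D,V_i,W_i)$ have pictures, then so does $(t,D,V,W)$.
\end{Lem}

\begin{proof}
Let $\Delta_i$ be a picture of $(t,D,V_i,W_i)$ for $i=1,2$, and let $\Delta_0$ be the picture of $(t,D,\emptyset,W)$ from Lemma \ref{empty}. After homeomorphisms, these are three copies of one marked disc. Choose two distinct points, in the interiors of the marks of $u$ and $v$ respectively. They divide the boundary into closed arcs $A_1,A_2$, where $A_i$ meets exactly the marks of the tips in $I_i$.

Glue $\Delta_1$ to $\Delta_0$ along $A_2$, and $\Delta_2$ to $\Delta_0$ along $A_1$. We obtain a disc whose boundary is the arc $A_1$ of $\Delta_1$ followed by the arc $A_2$ of $\Delta_2$. It inherits one mark for each tip, in the correct order. We call these the outer marks. We keep all the old strokes and all the points $q_x$.

Strokes from different discs meet only in a point of a mark, and both labels are within $50L$ of the corresponding tip. So (P1) and (P2) hold, and (P5) is inherited.

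We check (P3). A wire with both ends in $I_1\cap I_2$ is taken care of by $\Delta_0$. Any other wire with both ends in $I_i$ is taken care of by $\Delta_i$. There remain the wires with ends $a\notin I_2$ and $b\notin I_1$. Such a wire belongs to both $W_1$ and $W_2$. In $\Delta_1$ it leads from the outer mark of $a$ to the mark of $b$, which is shared with $\Delta_0$. In $\Delta_0$ it leads to the mark of $a$, which is shared with $\Delta_2$. In $\Delta_2$ it leads to the outer mark of $b$.

For (P4), let $x\in V_1$ be an entry, the other case being symmetric. If $f(x)\in I_1$, then $\Delta_1$ suffices. Otherwise $\Delta_1$ joins $q_x$ to the mark of $f(x)$ in $\Delta_0$. Stop the given chain at its first tip $b\in I_1$. All its wires then belong to $W_2$. Follow the chain in $\Delta_0$ to the mark of $b$, which meets the mark of $b$ in $\Delta_2$. Then follow it backwards in $\Delta_2$ to the outer mark of $f(x)$. The labels used along the chain are within $20L$ of $x$.
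\end{proof}

\subsection{Separating colours}
The {\it colour} of a piece, and of each of its stems, is the component of $G_{t+L+1}$ containing the piece. A path that leaves such a component passes through height $t+L$. We will use this fact repeatedly.

\begin{Lem}\label{colours}
Suppose the pieces of a state have at least two colours. Then, after adding wires to $W$, the hypothesis of Lemma \ref{cut} holds for some $u,v$ and some non-empty $V_1,V_2$.
\end{Lem}

\begin{proof}
In this proof a stem means a stem of a piece of the state. Two stems are {\it close} if their distance is at most $\tau$. In that case there is a wire whose ends are their feet. A stem is {\it linked} to an arc $I$ if it is the first of a sequence of at most four stems, with consecutive ones close, and with the last foot in $I$. It suffices to find $I_1,I_2$ and a non-trivial division of the pieces such that all stems of pieces in $V_i$ are linked to $I_i$.

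Two stems of different colours {\it touch} if their distance is at most $\sigma$. Vertices realizing this have height at most $t+L+\sigma$. Stems of different colours with the same foot touch. We need two facts.

\smallskip
(A) {\it Let $\alpha,\alpha'$ be stems of one piece and $\beta,\beta'$ stems of a piece of another colour. If the two pairs of feet interlace, then one of $\alpha,\alpha'$ touches one of $\beta,\beta'$.}

Indeed, Lemma \ref{arch} gives vertices of the two arches at distance at most $\sigma$. They have height at most $t+L+\sigma$, so they lie on the stems.

\smallskip
(B) {\it Let $\alpha$ touch $\ell$, and suppose their feet interlace the feet of two stems $\beta,\beta'$ of one piece. Then one of $\beta,\beta'$ is close to one of $\alpha,\ell$.}

Take $z\in\alpha$ and $z'\in\ell$ with $d(z,z')\le\sigma$. Suppose both have height at least $t+3r+\sigma$. Then their stems and a geodesic between them form an arch of height at most $t+L+2\sigma$. By Lemma \ref{arch} it passes within $\sigma$ of $\beta$ or $\beta'$, which proves the claim. Otherwise the feet of $\alpha$ and $\ell$ are within $6\sigma$. By Lemma \ref{near}, the foot of $\beta$ or $\beta'$ is then within $600\sigma\le\tau$ of the foot of $\alpha$.

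\smallskip
Choose pieces $R_0,Y_0$ of different colours. If one of them has a stem that touches no stem of the other, name them so that $R_0$ has such a stem. We call the colour of $R_0$ {\it red}.

A {\it window} consists of two non-red stems $\ell,\ell'$, possibly equal, and one of the closed arcs $I$ determined by their feet. We write $I^*$ for the other closed arc. A red stem that touches neither $\ell$ nor $\ell'$ is {\it inner} if its foot lies in $I$, and {\it outer} otherwise. The window is {\it good} if
\begin{enumerate}[(i)]
\item no red piece has both an inner and an outer stem;
\item $R_0$ has no inner stem;
\item every stem of $Y_0$ is linked to $I$.
\end{enumerate}
By (A), condition (i) holds whenever $\ell,\ell'$ are stems of one piece.

\smallskip
{\it Step 1. There is a good window.}

Suppose a stem $\alpha_0$ of $R_0$ touches no stem of $Y_0$. Let $I$ be the smallest arc that contains the feet of all stems of $Y_0$ and avoids the foot of $\alpha_0$. Take for $\ell,\ell'$ stems of $Y_0$ at its ends. Then (i) and (iii) hold. Since $\alpha_0$ is outer, so does (ii).

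Otherwise every stem of $Y_0$ touches a stem of $R_0$. We claim that $Y_0$ has stems $\ell,\ell'$ such that each of its stems is joined to one of them by a sequence of at most four stems, with consecutive ones close. If not, there are stems $\beta_1,\beta_2,\beta_3$ of $Y_0$, touching stems $\alpha_1,\alpha_2,\alpha_3$ of $R_0$, such that the sets $\alpha_i\cup\beta_i$ are more than $\tau$ apart.

Let $H_1$ be $R_0$ together with the parts of the $\alpha_i$ of height at least $t+3L/2$. Define $H_2$ in the same way from $Y_0$ and the $\beta_i$, and let $H_3=\{h\le t-2\sigma\}$. Choose $x_i\in\beta_i$ within $\sigma$ of $\alpha_i$. Join $x_i$ to $H_1$ by a shortest path to $\alpha_i$ followed by part of $\alpha_i$. Join it to $H_2$ along $\beta_i$, and to $H_3$ along its root path. These paths stay within $2\sigma$ of $\alpha_i\cup\beta_i$, which gives condition (2) of Lemma \ref{hubs}. Condition (1) follows by comparing heights and colours. This contradiction proves the claim.

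With these $\ell,\ell'$, both arcs satisfy (i) and (iii). Hence one of them satisfies (ii).

\smallskip
{\it Step 2. Take a good window for which $I$ contains as many tips as possible. Then the stems of each non-red piece are all linked to $I$, or all linked to $I^*$.}

Suppose a non-red piece has a stem $\beta$ that is not linked to $I^*$ and a stem $\beta'$ that is not linked to $I$. Let $u,v,b,b'$ be the feet of $\ell,\ell',\beta,\beta'$. Then $u,b,v,b'$ are distinct and occur in this cyclic order, with $b\in I$. We consider two larger windows:
\begin{itemize}
\item $I'$, the arc from $u$ through $v$ to $b'$, with the stems $\ell,\beta'$;
\item $I''$, the arc from $b'$ through $u$ to $v$, with the stems $\beta',\ell'$.
\end{itemize}
Both satisfy (iii). Let $J'$ and $J''$ be the arcs between $b$ and $b'$ containing $v$ and $u$ respectively. A red stem has {\it type $J'$} if its foot lies in $J'$ and it touches neither $\beta$ nor $\beta'$. Type $J''$ is defined in the same way. By (A), no red piece has stems of both types.

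We make two observations about a red stem $\alpha$. First, if its foot is outside $I$, then it does not touch $\beta$, since $\beta$ is not linked to $I^*$. Second, if $\alpha$ touches $\ell'$, then it has type $J'$. Indeed, $v\in I\cap I^*$, so neither $\beta$ nor $\beta'$ is close to $\alpha$ or $\ell'$. By (B), the foot of $\alpha$ is therefore not in $J''$.

Suppose $\alpha$ is inner for $I'$. If its foot is in $I$, then either it is inner for $I$, or it touches $\ell'$ and has type $J'$. If its foot is outside $I$, then it has type $J'$ by the first observation. So $\alpha$ is inner for $I$ or has type $J'$.

Suppose instead that $\alpha$ is outer for $I'$. Its foot lies in $J''$ and not in $I$ or $J'$. By the two observations it touches neither $\beta$ nor $\ell'$. So it is outer for $I$ and has type $J''$.

It follows that $I'$ satisfies (i), and by symmetry so does $I''$. Moreover, a stem of $R_0$ that is inner for $I'$ has type $J'$, and one that is inner for $I''$ has type $J''$. These cannot both exist. So $I'$ or $I''$ is good, contradicting the choice of $I$.

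\smallskip
Finally, a red stem that touches $\ell$ or $\ell'$ is linked to both arcs. By (i), the conclusion of Step 2 therefore holds for red pieces as well. Put $I_1=I$ and $I_2=I^*$, and divide the pieces accordingly. By (iii) and (ii) we can put $Y_0$ in $V_1$ and $R_0$ in $V_2$.
\end{proof}

\subsection{Moving up}
Now suppose that $V\ne\emptyset$ and that all pieces have the same colour $D'$. A wire is {\it stranded} if it is not low and neither of its vertices is an ancestor of a vertex of $D'$.

\begin{Lem}\label{stranded}
Let $w\in W$ be stranded, with ends $u,v$. After adding to $W$ some wires that are not stranded, the hypothesis of Lemma \ref{cut} holds for $u,v$ and some $V_1,V_2$.
\end{Lem}

\begin{proof}
Let $w=\{z,z'\}$ and let $P$ be its trace, which is an arch. The stems of $z$ and $z'$ avoid $D'$, so $d(P,V)\ge L-\tau>\sigma$. Consider a piece, and those of its stems that are more than $\sigma$ from $P$. By Lemma \ref{arch} their feet all lie in the same arc $I_i$. Put the piece in $V_i$.

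Any other stem of the piece has a vertex $y$ within $\sigma$ of $P$. Every vertex of $P$ is within $\tau/2$ of the stem of $z$ or of $z'$. So one of these two stems has a vertex $y'$ with
$$d(y,y')\le\sigma+\tau/2\le\tau .$$
Then $\{y,y'\}$ is a wire from $f(y)$ to $u$ or $v$, and these tips lie in both arcs. This wire is not stranded, because $y$ is an ancestor of a vertex of $V\subset D'$.
\end{proof}

\begin{Lem}\label{up}
Suppose no wire of $W$ is stranded. Let $V'=V\cap G_{t+2L+1}$. Let $W'$ consist of the wires of $W$ that are not low, and the pairs $\{x,y\}$ where $x\in V$ is an entry and $y\in V$ is a neighbour of $x$. Then $(t+1,D',V',W')$ is a state. If it has a picture, so does $(t,D,V,W)$.
\end{Lem}

\begin{proof}
The new pairs are wires of $(t+1,D')$. Let $\{z,z'\}\in W$ be a wire that is not low, where $z$ is an ancestor of a vertex of $D'$. The ancestor of $z$ at height $t+1$ is a tip of $(t+1,D')$. From the ancestor of $z'$ at height $t+1$, ascend to $z'$, which takes at least $3\tau$ steps. Then follow a geodesic to $z$ and ascend to $D'$. After $i\ge3\tau$ steps, the height of this path exceeds $t+1$ by at least $\max\{2\tau,i-2\tau\}\ge i/2$. So it is a ray, and $\{z,z'\}$ is a wire of $(t+1,D')$.

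Take a picture of the new state and attach an annulus to its boundary. We put the marks of $(t,D)$ on the outer boundary, as follows. Let $X$ be a maximal set of net points of $(t+1,D')$ at mutual distance at least $1000s$. By Lemma \ref{compatible}, we can arrange that for each $x\in X$ the midpoints of the marks of $x$ and $p(x)$ lie on a common radial segment. Fix three concentric circles $C_1,C_2,C_3$ in the interior of the annulus, numbered outwards. We draw two kinds of strokes, starting and ending at midpoints of marks.

For each tip $y$ of $(t+1,D')$, choose $x\in X$ with $d(x,y)\le1001s$. Go radially from $y$ to $C_1$, along $C_1$ to the radius of $x$, radially to $C_2$, along $C_2$ to the radius of $p(y)$, and radially to $p(y)$. On $C_1$ use the arc from $y$ to $x$ given by Lemma \ref{near} at height $t+1$. On $C_2$ use the arc from $p(x)$ to $p(y)$ given by that lemma at height $t$. Label this stroke $p(y)$.

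For each low wire of $W$ with distinct ends, go radially from one end to $C_3$, along the arc given by Lemma \ref{near} with $\mu=9\tau$, and radially to the other end. Label this stroke by one of the ends.

Each arc used contains only tips within $1000\tau$ of the label of the stroke. If two new strokes meet, then two of their arcs have a tip in common, so their labels are within $2000\tau<L$. A new stroke meets the old picture only in the mark at its inner end. So (P1) and (P2) hold.

Condition (P3) holds for low wires by construction. For the other wires of $W$, extend the connection in the old picture by two new strokes.

For an entry $x\in V$, let $q_x$ be a point of the inner mark of its ancestor at height $t+1$. A new stroke gives (P4). It remains to check (P5) for an edge $xy$ with $x$ an entry. The wire $\{x,y\}$ joins $q_x$ to the inner mark of the ancestor of $y$. If $h(y)=h(x)$, this mark contains $q_y$. Otherwise $y$ is an entry of the new state, and this mark is $(y,50L)$-joined to $q_y$.
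\end{proof}

\begin{Lem}\label{all}
Every state has a picture.
\end{Lem}

\begin{proof}
If $V=\emptyset$, which is the case when $t+2L>n$, use Lemma \ref{empty}. Otherwise we use downward induction on $t$, then induction on $|V|$, and then, when there is only one colour, induction on the number of stranded wires.

If there are two or more colours, apply Lemmas \ref{colours} and \ref{cut}. Both $V_i$ are smaller than $V$. If there is one colour and a stranded wire $w$, apply Lemmas \ref{stranded} and \ref{cut}. The wire $w$ belongs to neither $W_1$ nor $W_2$. So each new state has a smaller $V$, or the same $V$ and fewer stranded wires. In the remaining case apply Lemma \ref{up}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{drawing}]
For each component $D$ of $G_{2L}$, take a picture of the state $(L,D,F\cap D\cap G_{3L},\emptyset)$. Place these finitely many discs disjointly in the plane. Add a stroke labelled $o$ that visits every mark, and is otherwise disjoint from the discs. For $x\in F$ with $h(x)<3L$, let $q_x$ be a point of this stroke.

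Strokes that meet still have labels within $100L$. By (P4) and (P5), for every edge $xy$ of $F$ the points $q_x,q_y$ are $(\{x,y\},60L)$-joined. Choose such a connected union of strokes for each edge, and let $R_x$ be the union of those chosen for the edges at $x$. Then $R_x$ is a connected finite union of curves, hence the image of a curve.

Let $S$ be the intersection graph of the sets $R_x$. It contains $F$. If $R_x$ meets $R_y$, then $d(x,y)\le 2(60L+1)+100L\le250L$.
\end{proof}

\section{Proof of Theorem \ref{Main} and Corollary \ref{spaces}}\label{section.proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $G'$ be the graph on $V(G)$ in which distinct vertices are adjacent if their distance in $G$ is at most $K$. It is connected and locally finite, and $d_{G'}=\lceil d_G/K\rceil$.

Modulo triangles of $G'$, each edge of $G'$ is equal to a geodesic of $G$ between its ends. A cycle of $G$ of length at most $K$ spans a clique in $G'$. So the cycle space of $G'$ is generated by triangles.

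Suppose $G'$ has a $3$-fat $K_{3,3}$ minor. Replace each of its edges by a geodesic of $G$. Sets that were at distance at least $3$ in $G'$ were more than $2K$ apart in $G$, and each has grown by at most $K/2$. This gives a $K$-fat $K_{3,3}$ minor in $G$, contrary to assumption.

Thus Proposition \ref{drawing} applies to $G'$. Together with Theorem \ref{string}, it gives for each $n$ a planar graph $\Pi_n$ on the ball of radius $n$ in $G'$ with two properties. The ends of an edge of $\Pi_n$ are within $250Lc$ in $G'$. The ends of an edge of the ball are within $c$ in $\Pi_n$.

Pass to a subsequence along which each pair of vertices is eventually adjacent or eventually non-adjacent, and let $\Pi$ be the limit graph. By local finiteness, the paths of length at most $c$ from a given vertex in all the $\Pi_n$ lie in a fixed finite set. So $\Pi$ has the same two properties, and therefore
$$\frac{d_{G'}}{250Lc}\le d_\Pi\le c\,d_{G'} .$$
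The graph $\Pi$ is countable and its finite subgraphs are planar, so it is planar \cite{DS}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{spaces}]
Containing a $K$-fat $H$ minor for every $K$ is a quasi-isometry invariant \cite{GP}. This gives one implication.

Conversely, suppose $X$ has no $K$-fat $K_{3,3}$ minor. Take a maximal set of points at mutual distance at least $K$, and form a graph $G$ by joining two of them when their distance is at most $3K$. Then $G$ is connected, locally finite and quasi-isometric to $X$, and $d_G\le\lceil d_X/K\rceil$. If $G$ had an $11$-fat $K_{3,3}$ minor, replacing its edges by geodesics would give a $K$-fat one in $X$.

Let $\pi$ send each point of $X$ to a nearest vertex of $G$. Realize a cycle $z$ of $G$ by geodesics in $X$. After subdivision, this loop bounds a singular $2$-chain mod $2$ whose simplices have diameter at most $K$. Applying $\pi$ to the vertices of the simplices, we see that a closed walk $z'$ of $G$ is a sum of triangles. Here $z'$ is obtained from $z$ by replacing each edge $xy$ by a walk that stays within distance $5$ of $x$ in $G$. So $z+z'$ is a sum of closed walks of length at most $11$. Now apply Theorem \ref{Main} with $11$ in place of $K$.
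\end{proof}

\section{Questions and remarks}\label{section.questions}

Theorem \ref{Main} is false without the assumption on the cycle space. Long subdivisions of $K_5$ have no $K_{3,3}$ minor, and they are not uniformly quasi-isometric to planar graphs. So the general question has to involve both Kuratowski graphs.

\begin{Qu}[Georgakopoulos--Papasoglu]
Is every connected graph with no $K$-fat $K_5$ or $K_{3,3}$ minor quasi-isometric to a planar graph?
\end{Qu}

The assumption on the cycle space was used only to make $\Sigma$ connected. Section 4 does not refer to $\Sigma$. It uses Lemma \ref{hubs} and the three properties of the cyclic orders in Lemmas \ref{near}, \ref{arch} and \ref{compatible}. So, for locally finite graphs, it would be enough to construct orders with these properties. When $\Sigma$ is disconnected, such orders can no longer be read off from a neighbourhood of the sphere. In a planar graph they depend on a choice of embedding, and the choices at different heights have to agree. We do not know how to make these choices using fat minors alone.

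It is also natural to replace $K_{3,3}$ by other graphs. The following is part of Conjecture 5.3 of \cite{A}.

\begin{Qu}
Let $H$ be a finite non-planar graph. Suppose $G$ has no $K$-fat $H$ minor and its cycle space is generated by cycles of bounded length. Is $G$ quasi-isometric to a graph with no $H$ minor?
\end{Qu}

Theorem \ref{Main} gives a positive answer for $H=K_{3,3}$ and locally finite $G$. For $H=K_{3,m}$, the argument of Lemma \ref{three} bounds the number of distant tips that a connected set near the sphere can reach. This suggests replacing the circle of tips by a graph with boundedly many branch points.

\begin{thebibliography}{99}

\bibitem{A} S. Albrechtsen, {\it A coarse Menger theorem for hyperbolic graphs, finitely presented groups, and more}, arXiv:2606.17605.

\bibitem{ADG1} S. Albrechtsen, M. Distel, A. Georgakopoulos, {\it Excluding $K_{2,t}$ as a fat minor}, arXiv:2510.14644.

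\bibitem{ADG2} S. Albrechtsen, M. Distel, A. Georgakopoulos, {\it Small counterexamples to the fat minor conjecture}, arXiv:2601.05761.

\bibitem{AJKW} S. Albrechtsen, R. W. Jacobs, P. Knappe, P. Wollan, {\it A characterisation of graphs quasi-isometric to $K_4$-minor-free graphs}, Combinatorica 45 (2025), Paper 61.

\bibitem{BBE} M. Bonamy, N. Bousquet, L. Esperet, C. Groenland, C.-H. Liu, F. Pirot, A. Scott, {\it Asymptotic dimension of minor-closed families and Assouad--Nagata dimension of surfaces}, J. Eur. Math. Soc. 26 (2024), 3739--3791.

\bibitem{CCTZ} H.-C. Chang, J. Conroy, Z. Tan, D. W. Zheng, {\it $O(1)$-distortion planar emulators for string graphs}, preprint, 2025.

\bibitem{C} S. Claytor, {\it Topological immersion of Peanian continua in a spherical surface}, Ann. of Math. 35 (1934), 809--835.

\bibitem{D} J. Davies, {\it String graphs are quasi-isometric to planar graphs}, preprint, 2025.

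\bibitem{DHIM} J. Davies, R. Hickingbotham, F. Illingworth, R. McCarty, {\it Fat minors cannot be thinned (by quasi-isometries)}, Anal. Geom. Metr. Spaces 14 (2026).

\bibitem{DS} G. A. Dirac, S. Schuster, {\it A theorem of Kuratowski}, Indag. Math. 16 (1954), 343--348.

\bibitem{FP} K. Fujiwara, P. Papasoglu, {\it Asymptotic dimension of planes and planar graphs}, Trans. Amer. Math. Soc. 374 (2021), 8887--8901.

\bibitem{GP} A. Georgakopoulos, P. Papasoglu, {\it Graph minors and metric spaces}, Combinatorica 45 (2025).

\bibitem{HIMW} R. Hickingbotham, F. Illingworth, P. Micek, B. Walczak, {\it Asymptotic dimension of graphs excluding an induced or fat minor}, arXiv:2610.22495.

\bibitem{JL} M. J{\o}rgensen, U. Lang, {\it Geodesic spaces of low Nagata dimension}, Ann. Fenn. Math. 47 (2022), 83--88.

\bibitem{LEC} A. Lempel, S. Even, I. Cederbaum, {\it An algorithm for planarity testing of graphs}, in: Theory of Graphs (Rome, 1966), Gordon and Breach, 1967, 215--232.

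\bibitem{M} J. P. MacManus, {\it Fat minors in finitely presented groups}, Combinatorica 45 (2025).

\bibitem{T} \'A. Tim\'ar, {\it Boundary-connectivity via graph theory}, Proc. Amer. Math. Soc. 141 (2013), 475--480.

\end{thebibliography}

\end{document}
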